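\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\MS}{\mathbb M}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\T}{\mathsf T}
\newcommand{\sS}{\mathsf S}
\newcommand{\mA}{\mathcal A}
\newcommand{\mK}{\mathcal K}
\newcommand{\mL}{\mathcal L}
\newcommand{\mM}{\mathcal M}
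\newcommand{\mN}{\mathcal N}
\newcommand{\mO}{\mathcal O}
\newcommand{\mX}{\mathcal X}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\mov}{\mathrm{mov}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\sq}{\sqrt{0^!}}
\newcommand{\vac}{|0\rangle}
\newcommand{\inv}[1]{\langle #1\rangle}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}

\title{Wall-crossing for Calabi--Yau fourfolds and beyond:\\ algebraic cycles, normal cones, and non-proper moduli}
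\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Joyce's wall-crossing formula for Calabi--Yau four categories is a rational equivalence between families of objects. No moduli space or torus-fixed locus has to be proper, and no equivariant parameter is inverted. This strengthens the localized homological formulae of Bojko and of Bojko--Kuhn--Liu--Thimm for slope stabilities on quivers, and for sheaves and stable pairs at walls with good moduli spaces. The formula is deduced from one that needs neither a Calabi--Yau condition nor an obstruction theory: the fundamental classes of intrinsic normal cones satisfy wall-crossing, for every quiver with relations and for sheaves in every dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

Moduli spaces of stable objects in an abelian category $\mA$ jump when the stability condition $\phi$ crosses a wall. Gross, Joyce and Tanaka \cite{GJT} proposed a universal formula for the effect on virtual fundamental classes:
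\begin{equation}\label{eq:WC}
\inv{\mM^{\phi'}_\alpha}=\sum_{\alpha_1+\dots+\alpha_n=\alpha}\widetilde U(\alpha_1,\dots,\alpha_n;\phi,\phi')\,
\big[\big[\cdots[\inv{\mM^\phi_{\alpha_1}},\inv{\mM^\phi_{\alpha_2}}],\dots\big],\inv{\mM^\phi_{\alpha_n}}\big].
\end{equation}
The bracket comes from Joyce's vertex algebra \cite{JoVA} on the homology of the moduli stack, and $\inv{\mM^\phi_\alpha}$ extends the virtual class to cases with strictly semistable objects. Joyce \cite{JoWC} proved \eqref{eq:WC} for perfect obstruction theories, building on Mochizuki \cite{Moc}.

In a Calabi--Yau four (CY4) category the virtual classes are those of Borisov--Joyce and Oh--Thomas \cite{BJ,OT}. Bojko \cite[Theorem 1.8]{Boj} proved \eqref{eq:WC}, equivariantly for a torus $\T$, for CY4 dg-quivers and local CY fourfolds. Bojko, Kuhn, Liu and Thimm \cite{BKLT} then proved it for CY4 categories with framing functors, in homology and in K-homology. Both works need the $\T$-fixed loci of the moduli spaces, and of several auxiliary spaces, to be proper, and both invert the equivariant parameters. They therefore exclude, for example, Hilbert schemes of points on a non-compact fourfold without symmetry. Where they apply, they see the Oh--Thomas cycle only through its image in the homology or K-homology of the stack.

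We remove properness and localization, pass from homology to algebraic cycles, and then remove the CY4 condition itself.

\subsection{Wall-crossing as a rational equivalence}

Let $\mM=\bigsqcup\mM_\alpha$ be the stack of objects that are semistable on a given wall, and suppose that $\mM_\alpha$ has a separated good moduli space $M_\alpha$. For a quiver one can take all representations at once, so that $M_\alpha$ is the affine scheme of semisimple ones. We set
\[
V_\alpha=\operatorname*{colim}_{Z\to\mM_\alpha}A(Z),
\]
where $A$ denotes rational equivariant Chow groups and $Z$ runs over families that are proper over $M_\alpha$. An element is thus a cycle on the base of a family, and the only relations are rational equivalence and pushforward. Joyce's construction lifts to $V$ and gives a Lie algebra $\widehat L$. The hat denotes the completion in the equivariant parameters that is also used in \cite{Boj}.

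\begin{theorem}[Corollary \ref{cor:CY4}]\label{thm:A}
Suppose that $\mM$ has a framing functor and the resolution property, as in Assumption \ref{ass}, and an additive CY4 obstruction theory. There are classes $\inv{\mM^\phi_\alpha}\in\widehat L$ that are independent of the framing, equal the Oh--Thomas cycles when there are no strictly semistable objects, and satisfy \eqref{eq:WC}.
\end{theorem}

When the fixed loci are proper, a cycle class map recovers the localized homological formula (Proposition \ref{prop:compare}). In general one can cap with tautological classes and push forward to $M_\alpha$, obtaining identities in its Chow group. These give numerical identities for any compactly supported cohomology class on $M_\alpha$.

\subsection{Removing the Calabi--Yau condition}

Virtual classes are extracted from the intrinsic normal cone $\fC_\mM$, which exists for every stack. Replacing $A(Z)$ by $A(Z\times_\mM\fC_\mM)$ gives a group $V^\fC$ that depends only on the classical stack $\mM$.

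\begin{theorem}[Proposition \ref{prop:VA} and Theorem \ref{thm:main}]\label{thm:B}
The group $V^\fC$ is a vertex algebra. Under Assumption \ref{ass} alone, the fundamental classes of the intrinsic normal cones of stable moduli spaces extend to classes satisfying \eqref{eq:WC} in its Lie algebra. The Behrend--Fantechi and Oh--Thomas constructions, where they exist, are homomorphisms $V^\fC\to V$.
\end{theorem}

No condition is put on the groups $\Ext^i(E,E)$ for $i\ge2$. Theorem \ref{thm:A} and its analogue for perfect obstruction theories are both images of Theorem \ref{thm:B}. Auxiliary spaces never have to be given obstruction theories, so the difficulty found in \cite[\S6.3]{Boj} does not arise.

\subsection{Quivers and stable pairs}

Theorem \ref{thm:A} applies to every CY4 dg-quiver with even Euler form, every torus preserving its CY4 structure, and every pair of slope stabilities. Theorem \ref{thm:B} gives a DT/PT formula on every quasi-projective scheme (Corollary \ref{cor:DTPT}). For local CY fourfolds this lifts \cite[Corollary 1.9]{Boj} to cycles and drops its hypotheses on the torus action. One consequence, which needs neither compactness nor a torus, is the identity
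\[
\pi_*[\Hilb^n(X)]^\vir=\frac1{n!}\,c_3(X)^{*n}\quad\text{in }A_n(\Sym^nX)_\QQ
\]
for suitable orientations, where $*$ is induced by addition of zero-cycles (Corollary \ref{cor:push}).

\subsection{The proof and earlier work}

Master spaces are due to Thaddeus \cite{Tha}. Their combination with flags is due to Mochizuki and Joyce, as is the definition of $\inv{\mM^\phi_\alpha}$ through pairs. Jouanolou devices were brought to this subject by Kuhn, Liu and Thimm, see \cite{KLT,BKLT}. Our localization formula for cones is proved by the specialization argument of Graber--Pandharipande \cite{GP}. The series \eqref{eq:ev} is the cycle version of the equivariant pushforward of \cite[Appendix B]{Boj}, and Liu \cite{Liu} uses a K-theoretic relative of $V$ in which families act as functionals.

We do not use the combinatorial part of \cite{JoWC}. It is replaced in \S\ref{sec:comb} by a short argument that combines three known ideas: the reduction to dimension vectors with entries $0$ and $1$ from \cite{GJT}, the square-zero variables of \cite{GPS}, and the factorizations of \cite{KS,Bri}.

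\subsection{What remains open}

We still assume a framing, which Karpov and Moreira \cite{KM} avoid for K-theoretic invariants of quasi-smooth stacks. We also assume good moduli spaces on the wall. This leaves out some weak stability conditions, such as slope stability for sheaves of dimension at least two, which \cite{Boj,BKLT} allow under their properness hypotheses. We expect Theorem \ref{thm:B} to hold without a framing, but we have not proved this.

\section{Some notation}

\begin{itemize}[wide]
\item We work over $\CC$. Stacks are Artin, locally of finite type and with affine diagonal, except for the higher stacks of \S\ref{sec:pres}. Complexes are graded cohomologically.

\item The torus $\T=\Gm^r$ is fixed and may be trivial. All spaces, maps and sheaves are $\T$-equivariant.

\item We fix $m\ge1$ and write
\[
A(X)=A^\T_*(X)_\QQ/(t_1^m,\dots,t_r^m).
\]
This is the rational Chow group of $X_{(m)}=X\times^\T(\CC^m\setminus0)^r$, see \cite{EG}. All constructions commute with lowering $m$. A hat denotes the inverse limit over $m$, taken in each degree.

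\item For a second torus $\sS=\Gm^n$ we define $A^\sS(X)$ in the same way from $A_*^{\T\times\sS}(X)$. It is a module over $\QQ[z_1,\dots,z_n]$, and $A^\sS(X)_\loc$ is obtained by inverting the non-zero linear forms in the $z_i$.

\item If $\sS$ acts trivially on $Z$, an equivariant complex on $Z$ splits as $K=K^\fix\oplus K^\mov$. Polynomials in Chern classes from $Z$ vanish in degrees above $\dim Z_{(m)}$. So for perfect $K$ the Euler class $e(K^\mov)$ acts invertibly on $A^\sS(X)_\loc$, for every $X$ over $Z$.

\item A \emph{test space} is a separated algebraic space of finite type that has the resolution property, equivariantly for the tori acting on it. By \cite{Tot,Gro} it has an equivariant \emph{Jouanolou device}: a torsor $Z'\to Z$ under a vector bundle, with $Z'$ an affine scheme (see also \cite[\S2]{BKLT}). Pullback to $Z'$ does not change Chow groups.

\item Equivariant vector bundles on an affine scheme are projective. So if $P$ is a bounded complex of vector bundles in degrees $\ge k$ on such a scheme, then
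\begin{equation}\label{eq:proj}
\Hom(P,Q)=0\qquad\text{for all }Q\in D^{<k}.
\end{equation}
\end{itemize}

\section{Counting objects with cones}

\subsection{Presentations of the intrinsic normal cone}\label{sec:pres}

For a stack $\mX$, let $\fC_\mX\subset\mathbb V(\LL_\mX[-1])$ be the intrinsic normal cone of \cite{AP} inside the normal sheaf. It is functorial. For a smooth map $\mathcal Y\to\mX$, the cone $\fC_{\mathcal Y}$ is the preimage of $\fC_\mX$ under the map of normal sheaves. The cone commutes with products, because it does so for schemes \cite[Proposition 3.13]{BF}.

Let $f\colon Z\to\mX$ be a map from a test space, and put $f^*\fC=Z\times_\mX\fC_\mX$. We define $A(f^*\fC)$ using Khan's rational Chow groups of higher stacks \cite{Kha}. These agree with the usual groups on algebraic spaces, and pullback along a torsor under a vector bundle stack is bijective. All computations will take place on the following algebraic spaces.

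\begin{definition}
A \emph{presentation} for $f$ is a complex $P$ of vector bundles in degrees $0$ and $1$, with a map $P\to f^*\LL_\mX$ whose cone lies in $D^{\le-1}$. Let $\mathcal I_P$ be $h^{-1}$ of that cone. We write $C_P\subset\Spec\Sym\mathcal I_P$ for the preimage of $f^*\fC$.
\end{definition}

Presentations exist: take the brutal truncation of a locally free resolution. They pull back along maps of test spaces, and $C_P$ commutes with this base change. The map $C_P\to f^*\fC$ is a torsor under the vector bundle stack $P^\vee$, so
\[
A(f^*\fC)=A(C_P).
\]
If $f$ is smooth, the fundamental class $[f^*\fC]$ corresponds to $[C_P]$.

For a vector bundle $K$, the \emph{stabilization} $P\oplus K^*$ is the presentation in which $K^*$ has degree $0$ and maps to zero. It satisfies $C_{P\oplus K^*}=C_P\times_ZK$.

\begin{lemma}\label{lem:stab}
If $Z$ is affine, any two presentations have isomorphic stabilizations.
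\end{lemma}

\begin{proof}
By \eqref{eq:proj}, the map $P_1\to f^*\LL_\mX$ lifts to $P_2$. Choose a vector bundle $K_1^*$ surjecting onto the kernel of $h^0(P_2)\to h^0(f^*\LL_\mX)$. Then $P_1\oplus K_1^*\to P_2$ is bijective on $h^1$ and surjective on $h^0$. Its fibre is perfect of amplitude $[0,2]$ and has no cohomology in positive degrees, so it is a vector bundle $K_2^*$. The triangle splits, since $\Hom(P_2,K_2^*[1])=0$.
\end{proof}

\subsection{Equivariant localization}

For a map $f\colon[Z/\sS]\to\mX$, we regard $f^*\fC$ and $f^*\LL_\mX$ as $\sS$-equivariant objects over $Z$. Suppose first that $\sS$ acts trivially on $Z$. Then $f$ is the same as a map $g\colon Z\to\mX^\sS=\operatorname{Map}(B\sS,\mX)$.

The natural map $(f^*\LL_\mX)^\fix\to g^*\LL_{\mX^\sS}$ has its cone in $D^{\le-2}$, because its source is the cotangent complex of the derived mapping stack (see \cite[\S1]{HL}, or \cite[Proposition 1]{GP} for schemes). So if $P$ is an equivariant presentation for $f$, then $P^\fix$ is a presentation for $g$, and $\mathcal I_P\to\mathcal I_{P^\fix}$ is surjective. Functoriality of the cone gives a closed immersion $i\colon C_{P^\fix}\to C_P$, which is equivariant for the trivial action on its source. Define
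\begin{equation}\label{eq:tau}
\tau\colon A(g^*\fC)\longrightarrow A^\sS(f^*\fC)_\loc,\qquad \tau(a)=\frac{i_*a}{e\big((P^\vee)^\mov\big)} .
\end{equation}

\begin{lemma}\label{lem:tau}
The map $\tau$ does not depend on $P$. It commutes with proper pushforward and smooth pullback in $Z$, with Chern classes, and with exterior products.
\end{lemma}

\begin{proof}
For independence, pass to a Jouanolou device. By Lemma \ref{lem:stab} it suffices to compare $P$ with $P\oplus K^*$. The new immersion is $C_{P^\fix}\times_ZK^\fix\to C_P\times_ZK$. So the numerator and the denominator of \eqref{eq:tau} are both multiplied by $e(K^\mov)$. The other statements follow by computing with pullbacks and exterior direct sums of presentations.
\end{proof}

Now let $\sS=\Gm$ act arbitrarily on a test space $Z$, and let $f\colon[Z/\sS]\to\mX$ be smooth. Write $T_f$ for the relative tangent bundle of $Z\to\mX$, and $\iota\colon Z^\sS\to Z$ for the fixed locus. The induced map $g\colon Z^\sS\to\mX^\sS$ is smooth, with relative tangent bundle $T_f^\fix$.

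\begin{proposition}\label{prop:loc}
In $A^\sS(f^*\fC)_\loc$ we have
\begin{equation}\label{eq:loc}
[f^*\fC]=\iota_*\,\frac{\tau[g^*\fC]}{e(T_f^\mov)} .
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $Z$ is affine, and embed it in a representation $W$ of $\T\times\sS$. The triangle $f^*\LL_\mX\to\LL_Z\to T_f^*$ gives a map from $P=[W^*\otimes\mO_Z\to T_f^*]$ to $f^*\LL_\mX$, with cone $\LL_{Z/W}$. So $P$ is a presentation. Since $f$ is smooth, $C_P$ is the ordinary normal cone $C_{Z/W}$. In the same way $C_{P^\fix}=C_{Z^\sS/W^\fix}$. Apply specialization to the normal cone \cite[\S5.2]{Ful} to the relation $[W^\fix]=e(W^\mov)\cap[W]$. This gives
\[
[C_{Z^\sS/W^\fix}]=e(W^\mov)\cap[C_{Z/W}],
\]
which is \eqref{eq:loc} because $W=P^\vee+T_f$ in K-theory.

In general, let $p\colon Z'\to Z$ be a Jouanolou device, a torsor under $K$. Let $\iota'$ be the inclusion of its fixed locus, and let $p_0\colon Z'^\sS\to Z^\sS$ be the induced map. Over $Z^\sS$ the torsor is $Z'^\sS\times_{Z^\sS}K^\mov$. Hence
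\[
p^*\iota_*b=\iota'_*\big(e(K^\mov)^{-1}\cap p_0^*b\big)
\]
for every class $b$. Since $T_{fp}=T_f+K$, the pullback of \eqref{eq:loc} is the same formula for $Z'$.
\end{proof}

\subsection{From cones to virtual classes}\label{sec:vir}

Following \cite[\S\S3.1--3.2]{Boj}, a \emph{CY4 obstruction theory} on $\mX$ is a map $\EE\to\LL_\mX$ with cone in $D^{\le-2}$ and with the following properties. The complex $\EE$ is perfect of even rank, it has a non-degenerate symmetric form $\EE\cong\EE^\vee[2]$ and an orientation, and the induced quadratic function vanishes on $\fC_\mX$.

We recall the local theory from \cite{OT,KP,Par}. An isotropic section $s$ of an oriented orthogonal bundle $O$ of even rank has a bivariant class $\sqrt e(O,s)$, supported on the zeros of $s$. Let $K\subset O$ be an isotropic subbundle orthogonal to $s$. Then \cite[Lemma 4.5]{KP} states that
\begin{equation}\label{eq:KP}
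\sqrt e(O,s)=e(K,s_2)\circ\sqrt e(K^\perp/K,s_1),
\end{equation}
where $s_1$ is the image of $s$, and $s_2$ is the restriction of $s$ to the zeros of $s_1$. The maximal isotropic subspaces containing $s$ form a proper surjective cover, and on this cover $\sqrt e(O,s)=\pm e(K,s)$. It follows that, with rational coefficients, $\sqrt e(O,s)$ is multiplicative under orthogonal sums.

Let $f\colon Z\to\mX$ with $Z$ affine, and let $P$ be a presentation. By \eqref{eq:proj} it lifts to a map $P\to f^*\EE$, and the form restricted to $P$ is null-homotopic. Both the lift and the null-homotopy are unique up to homotopy. We can therefore form the symmetric reduction (see \cite[Appendix C]{Par} and \cite[Appendix A]{Boj})
\[
P^\perp/P=\operatorname{fibre}\big(\operatorname{cone}(P\to f^*\EE)\to P^\vee[2]\big).
\]
This complex is perfect, self-dual and lies in $D^{\le-1}$. Hence it is $O_P^*[1]$ for an orthogonal bundle $O_P$ of even rank. The induced map $O_P^*\to\mathcal I_P$ is surjective, so $C_P\subset O_P$. The quadratic form of $O_P$ restricts on $C_P$ to the pullback of the quadratic function of $\EE$, so $C_P$ is isotropic.

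Stabilization gives $O_{P\oplus K^*}=O_P\oplus K\oplus K^*$. The orientation of $\EE$ orients $O_P$ through determinants. As in \cite[\S4]{OT}, we normalize this so that it respects orthogonal sums and makes $K$ positive in $K\oplus K^*$. With $s$ the tautological section of $O_P$ over $C_P$, set
\[
\sq=\sqrt e(O_P,s)\colon A(f^*\fC)=A(C_P)\longrightarrow A(Z).
\]
By Lemma \ref{lem:stab} and \eqref{eq:KP}, this does not depend on $P$. For a general test space we define $\sq$ on a Jouanolou device; two devices are compared on their fibre product. The same construction works $\sS$-equivariantly.

\begin{lemma}\label{lem:sq}\leavevmode
\begin{enumerate}[label=\roman*)]
\item The map $\sq$ commutes with proper pushforward, smooth pullback, Chern classes and exterior products.
\item Suppose that $g$ maps to an open part of $\mX^\sS$ on which the obstruction theory $\EE^\fix$ is oriented. Orient $O_P^\mov$ so that $O_P=O_{P^\fix}\oplus O_P^\mov$ as oriented bundles. Then
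\[
\sq\,\tau(a)=\nu\cap\sq(a),\qquad\text{where}\quad \nu=\frac{\sqrt e(O_P^\mov)}{e\big((P^\vee)^\mov\big)} .
\]
For $\sS=\Gm$ we have $\nu=\varepsilon/e(\Theta)$, where $\Theta$ is the part of $f^*\EE^\vee$ of positive weight and $\varepsilon$ is a locally constant sign.
\item Let $f$ be smooth. Suppose that $Z$ has a CY4 obstruction theory $\mathbb F$ which, on a Jouanolou device, is the oriented reduction of $f^*\EE$ along a lift of $T_f^*[-1]\to f^*\LL_\mX$. Then $\sq[f^*\fC]=[Z]^\vir$.
\end{enumerate}
\end{lemma}

The hypothesis of iii) is that of Park's virtual pullback diagram \cite{Par}.

\begin{proof}
Part i) follows from bivariance and multiplicativity of $\sqrt e$. For a proper map, pull back $P$ and $O_P$ from a Jouanolou device of its target.

In ii), the tautological section restricted to $C_{P^\fix}$ lies in $O_{P^\fix}=O_P^\fix$, so multiplicativity gives the formula. For $\sS=\Gm$, the positive weight part $O_P^+$ is maximal isotropic in $O_P^\mov$. Thus $\sqrt e(O_P^\mov)=\pm e(O_P^+)$, and the last claim follows from $f^*\EE^\vee=P^\vee-O_P+P$ in K-theory.

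For iii), take a self-dual resolution $[T\to O\to T^*]$ of $\mathbb F$. Then $O[1]$ is the reduction of $\mathbb F$ along $T^*$. Reducing in stages, it is also the reduction of $f^*\EE$ along $P=[T^*\to T_f^*]$. The maps $P\to f^*\LL_\mX$ and $T^*\to\LL_Z$ have the same cone. So $P$ is a presentation, and $C_P\subset O_P=O$ is the cone that defines $[Z]^\vir$ in \cite{OT}.
\end{proof}

Suppose instead that $\EE$ is a perfect obstruction theory, of amplitude $[-1,1]$. Then the cone of $P\to f^*\EE$ is already a shifted vector bundle $O_P^*[1]$. The Gysin map of $O_P$ gives $0^!\colon A(f^*\fC)\to A(Z)$. The same arguments apply to it, with $\nu=e((f^*\EE^\vee)^\mov)^{-1}$ and with Behrend--Fantechi classes.

\section{The formulation of wall-crossing via vertex algebras of cycles}

\subsection{Systems of moduli stacks}

Let $\mA$ be a $\CC$-linear abelian category with a $\T$-action and a moduli stack $\mM_\mA$, as in \cite[\S7]{AHH}. We use the following properties. The tangent complex at $E$ has cohomology $\Hom(E,E)$ and $\Ext^1(E,E)$ in degrees $-1$ and $0$. Maps from $B\Gm$ and from $[\mathbb A^1/\Gm]$ classify graded and filtered objects. Classes are taken in a quotient $\overline K$ of $K^0(\mA)$, they are locally constant in families, and only the zero object has class $0$.

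\begin{definition}\label{def:system}
A \emph{system} consists of a set $\Gamma\subset\overline K\setminus0$ and, for each $\alpha\in\Gamma$, a non-empty open substack $\mM_\alpha\subset\mM_\mA$ of objects of class $\alpha$. We write $\mM=\bigsqcup\mM_\alpha$ and require the following: if $E,F\ne0$ and the class of $E\oplus F$ lies in $\Gamma$, then $E\oplus F\in\mM$ if and only if $E,F\in\mM$.

A \emph{base} for $\mM$ consists of maps $\mM_\alpha\to B_\alpha$ to separated algebraic spaces of finite type, and proper maps $B_\alpha\times B_\beta\to B_{\alpha+\beta}$ compatible with $\oplus$, whenever $\alpha,\beta,\alpha+\beta\in\Gamma$.
\end{definition}

We adjoin the zero object as $\mM_0=B_0=\Spec\CC$. Let $\sS=\Gm^n$ scale the summands of a direct sum. This identifies the part of $\mM^n$ on which the sum lies in $\mM$ with an open substack of $\mM^\sS$. An obstruction theory on $\mM$ is \emph{additive} if its fixed part there is the product obstruction theory, including the form in the CY4 case. This holds for $\EE^\vee=\RHom(E,E)[1]$, see \cite[\S4.1]{Boj}. We always give $\mM^n$ the product orientation.

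\subsection{Cycles on families}

Fix a system and a base. A \emph{family} is a map $f\colon Z\to\mM_\alpha$ from a test space that is proper over $B_\alpha$. Maps between families are proper, so we can define
\[
V^\fC_\alpha=\operatorname*{colim}_{(Z,f)}A(f^*\fC),\qquad V_\alpha=\operatorname*{colim}_{(Z,f)}A(Z).
\]
We write $(Z,a)$ for the element represented by a class $a$. Let $V^\fC$ and $V$ be the direct sums over $\alpha\in\Gamma\cup\{0\}$. The rest of this subsection applies to both.

Let $f\colon[Z/\sS]\to\mM_\alpha$ be an $\sS$-equivariant family, and let $b$ be an equivariant class on it. For $k\in\mathbb N^n$ we get a class $b_k$ on the family $Z_k=Z\times^\sS\prod_i(\CC^{k_i+1}\setminus0)$. Put
\begin{equation}\label{eq:ev}
\ev(b)=\sum_{k}z^k\,(Z_k,b_k).
\end{equation}
On $Z_k$ the parameter $z_i$ becomes the class of the divisor $Z_{k-e_i}$. So $\ev$ is $\QQ[z_1,\dots,z_n]$-linear, and it extends to localized classes.

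\begin{lemma}\label{lem:twist}
Suppose that $\sS$ acts trivially on $Z$. Let $\mL=(\mL_1,\dots,\mL_n)$ be line bundles on $Z$, and let $b_\mL$ be the pullback of $b$, together with its family, along the corresponding map $Z\to Z\times B\sS$. Then
\[
(Z,b_\mL)=\sum_k\big(Z_k,\,c_1(\mL)^k\cap b_k\big).
\]
In particular, $\ev$ commutes with pullback along homomorphisms $\sS'\to\sS$ of tori.
\end{lemma}

\begin{proof}
Take $n=1$; in general, use a fibre product of the bundles below. Let $l=c_1(\mL)$, and choose $N$ with $l^{N+1}=0$. On the bundle of lines $\PP(\mL^{-1}\oplus\mO^{N+1})$, put $h=c_1(\mO(1))$. The section $\PP(\mL^{-1})$ has class $h^{N+1}$, and $\mO(1)$ restricts to $\mL$ on it. The subbundle $\PP(\mO^{k+1})=Z_k$ has class $(h-l)h^{N-k}$. All these spaces are smooth over $Z\times B\sS$. The formula follows by capping $b_{\mO(1)}$ with the identity
\[
h^{N+1}=\sum_{k=0}^Nl^k(h-l)h^{N-k}.
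\]
For the last statement, apply the formula on $Z\times\PP^{k'}$, with $\mL$ induced from the tautological $\sS'$-torsor on the product of projective spaces $\PP^{k'}$. Pushing forward along $\PP^{k'}$ extracts the coefficient of $z'^{k'}$ in the pullback of $z^k$.
\end{proof}

\subsection{Vertex algebras and Lie algebras}

Let $a$ and $b$ be classes on families of objects $E_1\in\mM_\alpha$ and $E_2\in\mM_\beta$. Let $\Gm$ scale the first summand of $E_1\oplus E_2$, and set
\[
Y(a,z)b=\ev\tau(a\times b)\in V^\fC_{\alpha+\beta}(\!(z)\!).
\]
If $\alpha+\beta\notin\Gamma\cup\{0\}$ we set $Y(a,z)b=0$. This is well defined by Lemma \ref{lem:tau}. Let $\vac$ be the class of the zero object, and let $Da$ be the coefficient of $z$ in $Y(a,z)\vac$.

Given an additive obstruction theory, we define $Y$ on $V$ in the same way, with $\nu\cap$ in place of $\tau$. In the CY4 case this reads
\begin{equation}\label{eq:YCY}
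Y(a,z)b=\ev\Big(\varepsilon\,\frac{a\times b}{e(\Theta)}\Big),
\end{equation}
where $\Theta=\RHom(E_2,E_1)[1]$ for the standard obstruction theory. This is the formula of \cite{JoVA} and \cite[\S4.3]{Boj}. As in those works, $\varepsilon$ compares the orientation of a direct sum with the product orientation.

\begin{proposition}\label{prop:VA}
The data $(V^\fC,\vac,D,Y)$ form a vertex algebra. Given an additive CY4 or perfect obstruction theory, $V$ is a vertex algebra too, and $\sq$, respectively $0^!$, is a homomorphism $V^\fC\to V$.
\end{proposition}

\begin{proof}
For classes $a_1,\dots,a_n$ on families of objects $E_1,\dots,E_n$, let $\Gm^n$ scale the summands of $\bigoplus E_i$, and put
\[
X(z_1,\dots,z_n)=\ev\tau(a_1\times\dots\times a_n).
\]
This is invariant under simultaneous permutations of the $a_i$ and the $z_i$. The only weights in $\Hom$ and $\Ext^1$ of $\bigoplus E_i$ are $z_i-z_j$. By Nakayama's lemma, all other weights can be dropped from a presentation $P$. So $X$ has poles only along $z_i=z_j$.

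We claim that $Y(a_1,z)Y(a_2,w)a_3$ is the expansion of $X(z,w,0)$ in $w/z$. Let $Z$ be the product of the three bases, and let $P'\subset P$ be the part fixed by the first factor of $\Gm^3$. It is a presentation for the pair $(E_1,E_2\oplus E_3)$. So Lemma \ref{lem:tau} gives
\[
a_1\times\tau(a_2\times a_3)=\frac{i_*(a_1\times a_2\times a_3)}{e\big((P'/P^\fix)^\vee\big)}\quad\text{in }A^{\Gm}(C_{P'})_\loc .
\]
After clearing a power of $w$, the coefficients of $a_1\times Y(a_2,w)a_3$ are the restrictions of this class to the families $Z\times\PP^k$. To apply $Y(a_1,z)$ we may use the pullback of $P$ to $Z\times\PP^k$. We then push forward from $C_{P'}$ to $C_P$ and divide by $e((P/P')^\vee)$, in which $w$ is replaced by the hyperplane class. After multiplication by a power of $z(z-w)$, the inverse of $e((P/P')^\vee)$ is a polynomial in $z$, $w$ and Chern classes from $Z$. By $\QQ[w]$-linearity of $\ev$, the hyperplane class can then be replaced by $w$ again. This proves the claim.

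Locality follows from the claim and the symmetry of $X$. The truncation to $\Gamma$ does no harm. If $\bigoplus E_i$ lies in $\mM$, so do all partial sums, and otherwise both compositions vanish.

The vacuum axioms hold because the pushforward of $a\times[\PP^k]$ along $\PP^k$ is zero for $k>0$. For translation covariance take $n=2$. The claim and Lemma \ref{lem:twist} give
\[
Y(a_1,z)Y(a_2,w)\vac=X(z,w),\qquad Y\big(Y(a_1,z)a_2,w\big)\vac=X(z+w,w).
\]
Differentiating at $w=0$ yields $[D,Y(a_1,z)]=\partial_zY(a_1,z)$.

The class $\nu$ is also symmetric and factors along $P^\fix\subset P'\subset P$, so the same proof applies to $V$. The last statement is Lemma \ref{lem:sq}.i) and ii).
\end{proof}

By \cite{Bor} we have $Y(a,z)\vac=e^{zD}a$, and $[a,b]=\Res_zY(a,z)b$ is a Lie bracket on
\[
L^\fC=\bigoplus_{\alpha\in\Gamma}V^\fC_\alpha/DV^\fC_\alpha,\qquad L=\bigoplus_{\alpha\in\Gamma}V_\alpha/DV_\alpha .
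\]

Let $N\to\mM_\alpha^\rig$ be a smooth map to the rigidification by scalars, and suppose that it lifts to a family $f\colon N\to\mM_\alpha$. Then $f$ is smooth, and we put
\[
\Omega(N)=\big(N,\ e(T_{N/\mM^\rig})\cap[f^*\fC]\big)\in L^\fC_\alpha .
\]
Two lifts differ by a line bundle. Apply Lemma \ref{lem:twist} to the action by scalars: the terms with $k>0$ lie in the image of $D$. So $\Omega(N)$ does not depend on the lift. If $N'\to N$ is a bundle of flag varieties of Euler characteristic $\chi$, pushforward gives
\begin{equation}\label{eq:fibre}
\Omega(N')=\chi\cdot\Omega(N).
\end{equation}

\subsection{Assumptions and the wall-crossing theorem}

A \emph{framing} is a $\T$-equivariant $\CC$-linear functor $\Phi$, defined in families, from the objects of $\mM$ to vector spaces. We require it to be exact on short exact sequences of such objects, and its dimension $d_\Phi(\alpha)$ must depend only on the class. It is \emph{faithful} if it is injective on endomorphisms.

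\begin{assumption}\label{ass}\leavevmode
\begin{enumerate}[label=\alph*)]
\item The set $\Gamma$ is finite. Each $\mM_\alpha$ is of finite type and has the $\T$-equivariant resolution property.
\item Each $\mM_\alpha$ has a good moduli space $M_\alpha$ in the sense of \cite{Alp}, and $M_\alpha\to B_\alpha$ is proper.
\item There is a faithful framing.
\end{enumerate}
\end{assumption}

Part b) imposes no compactness, because separated good moduli spaces always form a base. Indeed, the frame bundle $R$ of a faithful framing is an algebraic space, so it is affine over $M_\alpha=R/\!/G$, where $G$ is the structure group. For a cocharacter $\lambda$, the map $R^\lambda/\!/Z_G(\lambda)\to R/\!/G$ is finite by \cite{Lun}. Hence the maps $M_\beta\times M_\gamma\to M_{\beta+\gamma}$ are finite.

A \emph{weight} is a real linear combination of functions $d_\Phi$. A \emph{stability condition} is a map $\phi$ from $\Gamma$ to a totally ordered set with the following property. For each value $s$ there is a weight $\vartheta$ such that $\vartheta(\beta)$ is positive, zero or negative according as $\phi(\beta)$ is greater than, equal to or less than $s$. Examples are the slopes $\theta/\rho$, where $\theta$ and $\rho>0$ are weights.

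Call a subobject $0\ne E'\subsetneq E$ \emph{admissible} if $E'$ and $E/E'$ lie in $\mM$. An object $E\in\mM$ is \emph{$\phi$-semistable} if $\phi(E')\le\phi(E)$ for all admissible $E'$, and \emph{stable} if these inequalities are strict. For a faithful framing $\Phi$, the \emph{Joyce--Song space} $N^\phi_{\Phi,\alpha}$ parametrizes semistable $E$ of class $\alpha$ with a line in $\Phi(E)$ that lies in no $\Phi(E')$ with $E'$ admissible and $\phi(E')=\phi(E)$. We will see in \S\ref{sec:flags} that it is a family.

If all semistable objects of class $\alpha$ are stable, then $N^\phi_{\Phi,\alpha}$ is a projective bundle over their moduli space $M^\phi_\alpha$. We then write
\[
[\fC_{M^\phi_\alpha}]=\Omega(N^\phi_{\Phi,\alpha})/d_\Phi(\alpha).
\]
By \eqref{eq:fibre} this does not depend on $\Phi$, and it equals $(M^\phi_\alpha,[f^*\fC])$ when there is a universal family $f$.

\begin{theorem}\label{thm:main}
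Under Assumption \ref{ass} there are unique classes $\inv{\mM^\phi_\alpha}^\fC\in\widehat L^\fC_\alpha$ such that, for every faithful framing $\Phi$,
\begin{equation}\label{eq:JS}
\Omega(N^\phi_{\Phi,\alpha})=\sum_{\substack{\alpha_1+\dots+\alpha_n=\alpha\\ \phi(\alpha_i)=\phi(\alpha)}}\frac{d_\Phi(\alpha_1)}{n!}
\big[\inv{\mM^\phi_{\alpha_n}}^\fC,\big[\cdots[\inv{\mM^\phi_{\alpha_2}}^\fC,\inv{\mM^\phi_{\alpha_1}}^\fC]\cdots\big]\big].
\end{equation}
They have the following properties.
\begin{enumerate}[label=\roman*)]
\item The class $\inv{\mM^\phi_\alpha}^\fC$ is represented by families of $\phi$-semistable objects. It equals $[\fC_{M^\phi_\alpha}]$ if all semistable objects of class $\alpha$ are stable.
\item In the group of the nilpotent Lie algebra $\widehat L^\fC$, the product
\begin{equation}\label{eq:KS}
\prod_{s\text{ decreasing}}\exp\Big(\sum_{\phi(\alpha)=s}\inv{\mM^\phi_\alpha}^\fC\Big)
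\end{equation}
does not depend on $\phi$. Equivalently, \eqref{eq:WC} holds for all $\phi$ and $\phi'$.
\end{enumerate}
\end{theorem}

The proof is given in \S\ref{sec:proof}. The sums in \eqref{eq:WC} and \eqref{eq:JS} run over decompositions all of whose partial sums lie in $\Gamma$. The two forms of ii) are equivalent because the coefficients $\widetilde U$ are obtained by solving the equality of two such products for the factors of one of them \cite[\S5]{JoIV}.

\begin{corollary}\label{cor:CY4}
Suppose that $\mM$ also has an additive CY4 obstruction theory. Then the classes $\inv{\mM^\phi_\alpha}=\sq\inv{\mM^\phi_\alpha}^\fC\in\widehat L_\alpha$ satisfy \eqref{eq:WC}. They are determined by the image of \eqref{eq:JS} for any faithful framing. They equal $[M^\phi_\alpha]^\vir$ if all semistable objects of class $\alpha$ are stable. The same holds for an additive perfect obstruction theory.
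\end{corollary}

If $M^\phi_\alpha$ has no universal family, $[M^\phi_\alpha]^\vir$ is represented on the projective bundle, in the same way as $[\fC_{M^\phi_\alpha}]$.

\begin{proof}
Apply the homomorphism of Proposition \ref{prop:VA} to Theorem \ref{thm:main}. For a universal family $f$ on $M^\phi_\alpha$ we have $T_f=\mO$, and the obstruction theory of $M^\phi_\alpha$ is the reduction of $f^*\EE$ along $\mO[-1]$. So $\sq[f^*\fC]=[M^\phi_\alpha]^\vir$ by Lemma \ref{lem:sq}.iii). In general, the presentation in the proof of that lemma exists on a Jouanolou device of the projective bundle. It shows that $\sq[f^*\fC]$ there is the flat pullback of $[M^\phi_\alpha]^\vir$.
\end{proof}

\subsection{Comparison with localized homology}

\begin{proposition}\label{prop:compare}
In the situation of Corollary \ref{cor:CY4}, suppose that every $B_\alpha^\T$ is proper. Then there is a homomorphism from $\widehat L$ to the Lie algebra defined by \eqref{eq:YCY} on the localized equivariant homology $H^\T_*(\mM)_\loc$ of \cite[Appendix B]{Boj}. It sends virtual cycles to localized virtual classes.
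\end{proposition}

\begin{proof}
Choose a homogeneous polynomial $\sigma\ne0$ in $t_1,\dots,t_r$ that vanishes in the equivariant cohomology of $B_\alpha\setminus B_\alpha^\T$. Lift it to a class $\tilde\sigma$ supported on $B_\alpha^\T$. For a cycle $a$ on a family $Z$, the class $\tilde\sigma\cap\operatorname{cl}(a)$ has compact support. It therefore pushes forward to the ordinary homology of $(\mM_\alpha)_{(m)}$. The limit of these groups is $H_*^\T(\mM_\alpha)$. Dividing by $\sigma$ defines a map $\widehat V_\alpha\to H^\T_*(\mM_\alpha)_\loc$.

Any two compactly supported lifts satisfy $\sigma'\tilde\sigma=\tilde\sigma\tilde\sigma'=\sigma\tilde\sigma'$. So the map does not depend on choices. The same identity on $B_\alpha\times B_\beta$ shows that it respects direct sums. It commutes with Chern classes and with $D$, hence with \eqref{eq:YCY}. On classes pushed forward from $Z^\T$, the class $\tilde\sigma$ acts as $\sigma$, which gives the last claim.

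It remains to see that $\widehat L_\alpha=\widehat V_\alpha/D\widehat V_\alpha$. For a faithful framing, the operator $c_1(\Phi)\cap$ is locally nilpotent on $V_\alpha$, and its commutator with $D$ is $d_\Phi(\alpha)\neq0$. So $V_\alpha=\QQ[D]\otimes\ker(c_1(\Phi)\cap)$, and $D$ is split injective compatibly with $m$.
\end{proof}

Take $B=M$. The hypothesis holds if the Joyce--Song spaces for the constant stability condition have proper fixed loci, as is assumed in \cite{Boj}. Indeed, a fixed point of $M_\alpha$ is a sum of fixed stable objects, and each of these lifts to a fixed Joyce--Song pair by Borel's theorem.

The invariants of \cite{Boj,BKLT} are defined by the homological form of \eqref{eq:JS}. By Lemma \ref{lem:sq}.iii), they are the images of ours whenever both are defined and the orientation conventions are matched.

\section{Checking assumptions}

\subsection{Quivers}

Let $\mA$ be the category of finite-dimensional representations of a finite quiver with relations. Let $\T$ rescale the arrows, preserving the ideal of relations. Fix a dimension vector $\alpha_0$, and let $\mM$ consist of all non-zero representations of dimension at most $\alpha_0$.

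This is a system. Each $\mM_\alpha$ is the quotient of an affine scheme by $\GL(\alpha)$, so it has the resolution property and an affine good moduli space. The vector spaces at the vertices are framings, and their sum is faithful. Thus Assumption \ref{ass} holds with $B=M$, and every slope function is a stability condition.

For a CY4 dg-quiver we apply this to its degree $0$ representations. Their obstruction theory is additive, isotropic and orientable by \cite[\S\S3.4, 3.5, 4.1]{Boj}. So Corollary \ref{cor:CY4} holds whenever $\chi(\alpha,\alpha)$ is even on $\Gamma$.

\subsection{Sheaves and pairs}

Let $\overline X$ be a projective scheme with a linearized $\T$-action, and let $X\subset\overline X$ be open and invariant. Let $\mA$ be the category of triples $(W,F,W\otimes\mO\to F)$, where $W$ is a vector space and $F\in\operatorname{Coh}(\overline X)$. Sheaves are the triples with $W=0$. We assume that classes record $\dim W$ and the Hilbert polynomial of $F$.

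Let $\zeta$ be a homomorphism from $\overline K$ to a totally ordered abelian group. Call $E$ \emph{$\zeta$-semistable} if $\zeta(E)=0$ and $\zeta(E')\le0$ for all subobjects $E'$. For a fixed class, Gieseker stability, its twisted versions and Le Potier's stabilities for pairs all have this form.

\begin{proposition}\label{prop:sheaves}
Suppose that the $\zeta$-semistable objects of class $\alpha_0$ form an open substack of finite type. Consider those with $F$ supported in $X$. Their non-zero direct summands form a system that satisfies Assumption \ref{ass} with $B=M$.
\end{proposition}

\begin{proof}
A direct sum is $\zeta$-semistable exactly when its summands are, so we have the condition of Definition \ref{def:system}. Let $\beta$ be the class of a summand and $E''$ its complement. Then $\mM_\beta$ is the preimage of $\mM_{\alpha_0}$ under $-\oplus E''$, so it is open. The stack $\bigsqcup_\beta\mM_\beta\times\mM_{\alpha_0-\beta}$ parametrizes objects of $\mM_{\alpha_0}$ with an idempotent, so it is of finite type. Thus $\Gamma$ is finite and each $\mM_\beta$ is of finite type.

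For $X=\overline X$, we use the result of \cite[\S7.3]{AHH} that an open, quasi-compact locus of $\zeta$-semistable objects has a separated good moduli space. An object has the same support as its associated graded. So the condition of being supported in $X$ defines a saturated open substack, which again has a separated good moduli space.

The functors $W$ and $H^0(F\otimes G(k))$ are framings, for an equivariant vector bundle $G$ and $k\gg0$. The framing $W\oplus H^0(F(k))$ is faithful. Its frame bundle is affine over an open subset of a Quot scheme, hence quasi-projective with a linearized action. This gives the resolution property.
\end{proof}

The admissible subobjects are the proper non-zero ones with $\zeta=0$. So the stability conditions on this system describe the chambers and walls adjacent to $\zeta$. Let $X$ be a CY fourfold whose volume form is preserved by $\T$. Then Corollary \ref{cor:CY4} applies to compactly supported sheaves of even classes whenever orientations exist; see \cite[\S4.1]{Boj} for the known criteria.

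\begin{remark}
By \eqref{eq:JS}, the class $\inv{\mM^\phi_\alpha}$ is computed from the $\phi$-semistable objects alone. So the formulae for finitely many successive walls can be composed, after pushing them forward to a common system and base. For projective $X$ one takes all objects, over a point.
\end{remark}

\section{Applications}

\subsection{DT/PT wall-crossing in any dimension}

Keep $X\subset\overline X$, and fix a curve class $\beta$ of degree $b\geq0$. On triples with $\dim F\le1$ put $\zeta=b\dim W-\deg F$. A pair $\mO\to F$ of class $(1,\beta,n)$, where $n=\chi(F)$, is $\zeta$-semistable exactly when its cokernel is zero-dimensional. This condition is open. It is also bounded, since the Euler characteristic of a subscheme of degree $b$ is bounded below.

So Proposition \ref{prop:sheaves} applies. The classes in $\Gamma$ have the form $(1,\beta,n')$ or $kp$, where $p$ is the class of a point. Let $\DT_{\beta,n}$ parametrize the surjective pairs supported in $X$, and let $\PT_{\beta,n}$ parametrize those for which $F$ has no zero-dimensional subsheaf.

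\begin{corollary}\label{cor:DTPT}
For every such $X$,
\begin{equation}\label{eq:DTPT}
\sum_n[\fC_{\DT_{\beta,n}}]\,q^n=\exp\Big(\sum_{k>0}q^k\ad\inv{\mM_{kp}}^\fC\Big)\sum_n[\fC_{\PT_{\beta,n}}]\,q^n .
\end{equation}
Suppose that $X$ is a CY fourfold and that these stacks carry the oriented fixed-determinant CY4 obstruction theories of \cite[\S6.4]{Boj}. Then \eqref{eq:DTPT} holds for the Oh--Thomas cycles in $\widehat L$.
\end{corollary}

The second statement includes $X=\operatorname{Tot}(K_Y)$ for any smooth quasi-projective threefold $Y$, with the obstruction theories of \cite[\S7.2]{Boj}.

\begin{proof}
Let $\rho$ be the dimension of a faithful framing, and put $\phi_\pm=\pm\dim W/\rho$. For $\phi_+$, a pair is destabilized exactly by admissible subobjects with $W\ne0$. For $\phi_-$, it is destabilized exactly by zero-dimensional subsheaves. So the semistable pairs are the DT and the PT pairs respectively, and they are stable.

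Zero-dimensional sheaves are semistable of slope $0$ for both conditions, so $x=\sum_k\inv{\mM_{kp}}^\fC$ is the same for both. Classes with $\dim W=1$ commute, as their sums are not in $\Gamma$. Hence \eqref{eq:KS} reads
\[
\exp\Big(\sum[\fC_{\DT_{\beta,n}}]\Big)\exp(x)=\exp(x)\exp\Big(\sum[\fC_{\PT_{\beta,n}}]\Big),
\]
which is \eqref{eq:DTPT}.

For $\dim W=1$ the stack is the product of its rigidification with $B\Gm$. We add $\mO[-1]\oplus\mO[3]$ to the fixed-determinant obstruction theory to account for the second factor. For the complex $I=[\mO\to F]$ and a zero-dimensional sheaf $Q$, the fixed part of $\RHom(I\oplus Q,I\oplus Q)_0$ is $\RHom(I,I)_0\oplus\RHom(Q,Q)$. So the result is additive, and Corollary \ref{cor:CY4} applies.
\end{proof}

\subsection{Cycles on the good moduli space}

Let $\T$ be trivial and let $X$ be a CY fourfold as in Corollary \ref{cor:DTPT}. Assume, as in \cite[\S4.1]{Boj}, that the signs $\varepsilon$ depend only on the classes. Write $\pi_*$ for pushforward to the good moduli spaces, and $*$ for the product on their Chow groups induced by direct sum. For $\beta=0$ these spaces are $\Sym^nX$.

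\begin{corollary}\label{cor:push}
For a suitable choice of orientations,
\[
\pi_*[\DT_{\beta,n}]^\vir=\sum_{k\ge0}\frac1{k!}\,c_3(X)^{*k}*\pi_*[\PT_{\beta,n-k}]^\vir .
\]
In particular $\pi_*[\Hilb^n(X)]^\vir=c_3(X)^{*n}/n!$ in $A_n(\Sym^nX)_\QQ$.
\end{corollary}

\begin{proof}
The moduli space of skyscraper sheaves is $X$, with obstruction bundle $\Lambda^2T_X$. Let $x_1,\dots,x_4$ be the Chern roots of $T_X$, whose sum is zero. Then
\[
\inv{\mM_p}=\pm(x_1+x_2)(x_1+x_3)(x_2+x_3)=\mp c_3(X).
\]
Orient $\mM_p$ so that this is $c_3(X)$. Then orient the stacks of pairs, by induction on $n$, so that $\varepsilon=1$ for the sum of a point and a pair.

The map $\pi_*$ kills the image of $D$. Let $a$ have class $kp$ and let $b$ be a class on pairs. By \eqref{eq:YCY}, $\pi_*[a,b]$ is the pushforward of $\Res_z\varepsilon\,e(\Theta)^{-1}\cap(a\times b)$. Here $\Theta$ has rank $k$, so $e(\Theta)^{-1}=z^{-k}+O(z^{-k-1})$. Thus $\pi_*[a,b]$ vanishes for $k>1$ and equals $\pi_*a*\pi_*b$ for $k=1$. Now apply $\pi_*$ to Corollary \ref{cor:DTPT}.
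\end{proof}

\section{Proving wall-crossing}\label{sec:proof}

We prove Theorem \ref{thm:main} for a fixed $m$. Since $d_\Phi(\alpha)>0$, equation \eqref{eq:JS} for one faithful framing determines the classes by induction on $d_\Phi$. So they are unique and compatible with lowering $m$.

For the same reason it suffices to treat finitely many framings $\Phi_c$ at a time. We assume that one of them is faithful, and that their dimensions span the weights needed for $\phi$ and $\phi'$. We call the indices $c$ \emph{colours} and write $d(\alpha)=(d_{\Phi_c}(\alpha))_c$.

\subsection{Flags}\label{sec:flags}

Let $I$ be a finite coloured set, and let $|I|$ be the vector counting its elements of each colour. Write $\mM_I$ for the union of the $\mM_\alpha$ with $d(\alpha)=|I|$, and $L_I^\fC$ for the corresponding sum. For $\eta\in\RR^I$ and $J\subset I$ put $\eta(J)=\sum_{i\in J}\eta_i$. Assume that $\eta(I)=0$, and order the elements of each colour by decreasing $\eta_i$.

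A \emph{flagged object} is an $E\in\mM_I$ with a full flag in each $\Phi_c(E)$. We label the successive quotients $\mL_i$ of the flags by the elements $i\in I$ in this order, starting from the line. For an admissible $E'\subset E$, let $I(E')\subset I$ be the set of places where the intersection of the flags with the $\Phi_c(E')$ jumps. Call the flagged object \emph{$\eta$-semistable} if $\eta(I(E'))\le0$ for all admissible $E'$. Let $\mN^\eta$ be the stack of such objects.

Suppose that $\eta$ is rational, with distinct entries in each colour. The joint frame bundle $R$ of the $\Phi_c$ is affine over $M_\alpha$, and $\bigotimes\mL_i^{-\eta_i}$ is ample on the flag variety $\Fl$. Cocharacters that have a limit in $R$ give filtrations of $E$ with admissible steps. The Hilbert--Mumford weight of such a filtration is a positive combination of the numbers $-\eta(I(E'))$ over its steps; compare \cite{Kin}. So $\eta$-semistability is GIT semistability on $R\times\Fl$ relative to $M_\alpha$. We draw three consequences.
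\begin{enumerate}[label=(G\arabic*)]
\item The stack $\mN^\eta$ is open in the flag bundle. It has a good moduli space that is projective over $\bigsqcup M_\alpha$.
\item If there are no strictly semistable points, the rigidification of $\mN^\eta$ is that algebraic space. Indeed, stabilizers are then finite modulo scalars. They are also connected, being unit groups of subalgebras of $\End(E)$.
\item A direct sum of flagged objects is semistable if and only if each summand has total $\eta$-weight zero and is semistable. Necessity is clear. For sufficiency, recall from \cite{Kem} that an unstable point fixed by a torus is destabilized by a cocharacter commuting with that torus.
\end{enumerate}
The same statements hold with partial flags or without flags. In particular they apply to $\phi$-semistability and to the Joyce--Song spaces. Here the weight $\vartheta$ may be taken rational, because $\Gamma$ is finite.

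Call $\eta$ \emph{generic} if $\eta(J)\ne0$ for all $\emptyset\ne J\subsetneq I$. As $\eta$ moves in a chamber of generic vectors, its decreasing rearrangement moves continuously and stays generic. So $\mN^\eta$ depends only on the chamber. Let $N^\eta$ be its rigidification. Trivializing one $\mL_i$ gives a lift $N^\eta\to\mM_I$. This map is quasi-projective, so $N^\eta$ has the resolution property, and it is a family by (G1) and (G2). The same argument shows that the Joyce--Song spaces are families. Put
\[
F(\eta)=\Omega(N^\eta)\in L^\fC_I .
\]

\subsection{Wall-crossing for flags}

\begin{proposition}\label{prop:simple}
Let $I=I'\sqcup I''$, and suppose that $I'$ and $I''$ are the only non-empty proper subsets on which $\eta$ sums to zero. Let $\eta^\pm$ be nearby generic vectors with $\pm\eta^\pm(I')>0$. Then
\[
F(\eta^-)=F(\eta^+)+\big[F(\eta|_{I'}),F(\eta|_{I''})\big].
\]
\end{proposition}

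\begin{proof}
If $I$ consists of two elements of the same colour, then $N^{\eta^+}=N^{\eta^-}$ and the bracket vanishes by antisymmetry. In all other cases we can move $\eta$ slightly along its wall so that it is rational, with distinct entries in each colour. Then $N^+=N^{\eta^+}$ parametrizes the objects of $\mN^\eta$ with no admissible subobject $E'$ such that $I(E')=I'$. Likewise $N^-=N^{\eta^-}$ parametrizes those with none such that $I(E')=I''$.

\emph{The master space.} Choose $i\in I'$ and $j\in I''$. Let $\MS$ parametrize objects of $\mN^\eta$ with a non-zero vector $(s_i,s_j)\in\mL_i\oplus\mL_j$, subject to two conditions: the object lies in $N^-$ if $s_i=0$, and it lies in $N^+$ if $s_j=0$.

Consider GIT on $\PP(\mL_i\oplus\mL_j)$, relative to the good moduli space of $\mN^\eta$, for the line bundle $\mO(2)\otimes\mL_i\otimes\mL_j$. A non-trivial degeneration inside $\mN^\eta$ comes from a subobject with jump set $I'$ or $I''$. Its weight is non-zero. It destabilizes exactly when the vector lies in $\mL_i$, respectively in $\mL_j$. So $\MS$ is the rigidified semistable locus. As in (G1) and (G2), it is an algebraic space projective over $\bigsqcup M_\alpha$.

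Let $\sS=\Gm$ scale $s_i$. More precisely, on $[\MS/\sS]$ we let $s_i$ be a section of $\mL_i\otimes\mK^{-1}$, where $\mK$ is the line bundle with $c_1(\mK)=z$. The stack $[\MS/\sS]$ is quasi-projective over $\mM_I\times B\sS$. So the forgetful map $f\colon[\MS/\sS]\to\mM_I$ is a smooth equivariant family, with
\[
T_f=T_\Fl+\mL_i\otimes\mK^{-1}+\mL_j .
\]

\emph{The fixed loci.} The divisors $N^-=\{s_i=0\}$ and $N^+=\{s_j=0\}$ are fixed. Away from them, a fixed point is a flagged object with a grading for which $\mL_i$ has weight $1$ and $\mL_j$ has weight $0$; this description also holds in families. By (G3) and the hypothesis on $\eta$, such a grading has exactly two summands, with jump sets $I'$ and $I''$. So the remaining fixed locus is $N^{\eta|_{I'}}\times N^{\eta|_{I''}}$, restricted to the pairs of classes whose sum lies in $\Gamma$.

\emph{Residues.} Cap \eqref{eq:loc} with $e(T_\Fl)$, apply $\ev$, and take the residue in $z$ modulo the image of $D$. The left side is a power series, so it contributes $0$. There are three terms on the right.
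\begin{enumerate}[label=\arabic*)]
\item On $N^-$ the torus acts trivially on the object. So $\tau$ is the identity, $T_\Fl$ is fixed, and $e(T_f^\mov)=-z+c_1(\mL_i)$. For classes $a$ independent of $z$ we have $\ev(a)=a$. The residue is $-F(\eta^-)$.
\item On $N^+$ the torus acts on the object by scalars. Again $\tau$ is the identity and $T_\Fl$ is fixed, but now $e(T_f^\mov)=z+c_1(\mL_j\otimes\mL_i^{-1})$ and $\ev(a)=e^{zD}a$. The residue is $F(\eta^+)$.
\item On the third locus $\mL_i\otimes\mK^{-1}$ and $\mL_j$ are trivial, so $T_f^\mov=T_\Fl^\mov$. The denominator therefore cancels against $e(T_\Fl)$ and leaves $e(T_\Fl^\fix)$. This is the product of the Euler classes of the flag bundles of the two summands. The torus scales the first summand, so by the definition of $Y$ the residue is $[F(\eta|_{I'}),F(\eta|_{I''})]$.
\end{enumerate}
These three residues add up to zero, which is the claim.
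\end{proof}

\subsection{Projecting flags to objects}\label{sec:comb}

Fix a coloured set $\mathbf I$ with $|\mathbf I|\ge d(\alpha)$ for all $\alpha\in\Gamma$. Take commuting variables $u_i$, $i\in\mathbf I$, with $u_i^2=0$, and put $u^I=\prod_{i\in I}u_i$. Consider the nilpotent Lie algebra
\[
\mathfrak g=\bigoplus_{\emptyset\ne I\subset\mathbf I}u^I L^\fC_I\ \subset\ L^\fC\otimes\QQ[u_i]/(u_i^2).
\]
Two of its summands commute if their index sets meet.

For $\xi\in\RR^{\mathbf I}$, let $\bar\xi(I)$ be the mean of $\xi$ over $I$. For disjoint non-empty $I$ and $J$, let $H_{I,J}$ be the hyperplane $\bar\xi(I)=\bar\xi(J)$. It determines the unordered pair $\{I,J\}$. If $\xi$ lies on none of these hyperplanes, every vector $\xi|_I-\bar\xi(I)$ is generic. We then put $F_I=F(\xi|_I-\bar\xi(I))$ and
\[
g(\xi)=\prod_{\bar\xi(I)\text{ decreasing}}\exp(u^IF_I).
\]
Sets with equal means meet, so their order does not matter.

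\begin{lemma}\label{lem:g}
The element $g(\xi)\in\exp\mathfrak g$ does not depend on $\xi$.
\end{lemma}

\begin{proof}
Inside a chamber the $F_I$ are constant, and only commuting factors change places. So let $\xi$ cross a single hyperplane $H_{I,J}$ at a point $\xi^0$, passing from $\bar\xi(I)>\bar\xi(J)$ to the opposite inequality. Only $F_{I\sqcup J}$ changes. By Proposition \ref{prop:simple}, it increases by $[F_I,F_J]$.

Group the factors by their means at $\xi^0$. Within one group any two sets meet, except for $I$ and $J$. The set $I\sqcup J$ lies in the same group as these two. Put $a=u^IF_I$ and $b=u^JF_J$. The crossing replaces $e^ae^b$ by $e^be^{[a,b]}e^a$. These are equal because $[a,b]$ commutes with $a$ and $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $U_c$ be the sum of the $u_i$ of colour $c$. For $x\in L^\fC_\alpha$ put
\[
\kappa(x)=U^{d(\alpha)}x=d(\alpha)!\sum_{|I|=d(\alpha)}u^Ix,
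\]
in multi-index notation. This is an injective homomorphism $L^\fC\to\mathfrak g$. Its image consists of the elements invariant under colour-preserving permutations of $\mathbf I$. Such a permutation takes $g(\xi)$ to the product for the permuted vector. So by Lemma \ref{lem:g} we have $g(\xi)=\kappa(h)$ for a unique $h\in\exp L^\fC$.

The classes with $\phi(\alpha)=s$ span a subalgebra. By induction on the dimension of a faithful framing, there is a unique factorization
\[
h=\prod_{s\text{ decreasing}}\exp(x_s),\qquad x_s\in\bigoplus_{\phi(\alpha)=s}L^\fC_\alpha .
\]
Define $\inv{\mM^\phi_\alpha}^\fC$ to be the components of the $x_s$. Then ii) holds, because $h$ does not depend on $\phi$.

We now prove \eqref{eq:JS}. Fix a value $s$, a weight $\vartheta=\sum\vartheta_cd_{\Phi_c}$ for it, and a colour $o$ with $\Phi_o$ faithful. Choose $i_0\in\mathbf I$ of colour $o$. For small $\delta>0$, take $\xi$ off all the hyperplanes, with
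\[
\xi_{i_0}=\vartheta_o+\delta+O(\delta^2),\qquad \xi_i=\vartheta_{c}+O(\delta^2)\quad\text{for $i\ne i_0$ of colour $c$}.
\]
In $g(\xi)$ the factors with $\vartheta>0$ come first, then those with $\vartheta=0$, and then those with $\vartheta<0$. A factorization of this shape is unique. So the product $g_0$ of the middle factors equals $\exp\kappa(x_s)$.

Among the middle factors, those with $i_0\in I$ have mean $\delta/\#I+O(\delta^2)$, while the others have mean $O(\delta^2)$. The former therefore come first, and they commute with each other. Hence
\begin{equation}\label{eq:g0}
g_0=\exp(y)\cdot g_0|_{u_{i_0}=0},\qquad y=\sum_{I\ni i_0,\ \vartheta(|I|)=0}u^IF_I .
\end{equation}

Let $I$ be one of the sets in this sum, and put $\eta=\xi|_I-\bar\xi(I)$. For an admissible $E'$ with jump set $J$ we have
\[
\eta(J)=\vartheta(E')+\delta\Big(1_{i_0\in J}-\frac{\#J}{\#I}\Big)+O(\delta^2).
\]
The element $i_0$ is the first of its colour, so $i_0\in J$ means that the line $\mL_{i_0}\subset\Phi_o(E)$ lies in $\Phi_o(E')$. Thus a flagged object is $\eta$-semistable exactly when $(E,\mL_{i_0})$ is a Joyce--Song pair. The rest of the flags is arbitrary, so \eqref{eq:fibre} gives
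\[
F_I=\sum_{d(\alpha)=|I|}(d(\alpha)-e_o)!\ \Omega(N^\phi_{\Phi_o,\alpha}).
\]

For $x\in L^\fC_\alpha$ define
\[
\kappa_0(x)=\kappa(x)|_{u_{i_0}=0},\qquad \kappa'(x)=u_{i_0}U^{d(\alpha)-e_o}x,\qquad \partial x=d_{\Phi_o}(\alpha)\,x .
\]
The map $\kappa'$ is injective, and
\[
\kappa=\kappa_0+\kappa'\partial,\qquad [\kappa_0(x),\kappa'(x')]=\kappa'[x,x'],\qquad y=\kappa'\Big(\sum_{\phi(\alpha)=s}\Omega(N^\phi_{\Phi_o,\alpha})\Big).
\]
Equation \eqref{eq:g0} now reads $\exp(\kappa_0x_s+\kappa'\partial x_s)=\exp(y)\exp(\kappa_0x_s)$. Since $u_{i_0}^2=0$, the formula for the derivative of the exponential map gives
\[
\sum_{\phi(\alpha)=s}\Omega(N^\phi_{\Phi_o,\alpha})=\sum_{n\ge1}\frac1{n!}(\ad x_s)^{n-1}(\partial x_s).
\]
This is \eqref{eq:JS}.

It remains to prove i). By (G3), a direct sum in $\mM$ of semistable objects of the same phase is semistable. So \eqref{eq:JS} shows, by induction, that $\inv{\mM^\phi_\alpha}^\fC$ is represented by semistable families. In particular it vanishes if there are no semistable objects. If all semistable objects of class $\alpha$ are stable, then none of them is a non-trivial direct sum, and only the term $n=1$ of \eqref{eq:JS} survives. This gives $\inv{\mM^\phi_\alpha}^\fC=[\fC_{M^\phi_\alpha}]$.
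\end{proof}

\end{document}
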